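\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\let\al=\alpha
\let\g=\gamma
\let\la=\lambda
\let\om=\omega
\let\th=\theta
\let\pa=\partial
\let\wt=\widetilde
\def\eps{\varepsilon}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\mathrm e}
\def\ii{\mathrm i}
\def\dd{\,\mathrm d}
\def\pv{\operatorname{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Roll-up of finite vortex sheets]{Algebraic spiral roll-up of finite vortex sheets for the 2-D incompressible Euler equations}
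\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a class of vortex sheets of finite length roll up into algebraic spirals. The initial sheet is a finite union of analytic arcs whose circulation grows like a small power of the distance from the end points. No symmetry, self-similarity or sign is assumed. We solve the Cauchy problem for the Birkhoff--Rott equation and show that every tip and junction instantly becomes the centre of a Kaden spiral, which is asymptotically self-similar as $t\to0$. The result covers the wake of a wing with loading $(1-x^2)^p$ for small $p$, where it gives an energy-conserving weak solution of the Euler equations. The Kelvin--Helmholtz instability inside the spirals is overcome by working with complex values of $\log t$.
\end{abstract}

\maketitle

\section{Introduction}

A vortex sheet is a solution of the planar Euler equations
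\begin{equation}\label{Euler}
\pa_tu+u\cdot\nabla u+\nabla\Pi=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0,
\end{equation}
whose vorticity $\om=\operatorname{curl}u$ is a measure carried by curves. With $\R^2\simeq\C$ and a star for the complex conjugate, the Biot--Savart law reads
\begin{equation}\label{BS}
u^*(t,z)=\frac1{2\pi\ii}\int\frac{\dd\om(t,z')}{z-z'}.
\end{equation}
Let $Z(t,z)$ be the position at time $t$ of a point $z$ of the initial sheet $S_0$. Then $\om(t)$ is the image of $\om_0$ under $Z(t,\cdot)$, and $Z$ obeys the Birkhoff--Rott equation \cite{Birkhoff,Rott}
\begin{equation}\label{BR}
\pa_tZ^*(t,z)=\frac1{2\pi\ii}\pv\int_{S_0}\frac{\dd\om_0(z')}{Z(t,z)-Z(t,z')},\qquad Z(0,z)=z.
\end{equation}

Delort \cite{Delort} obtained global weak solutions of \eqref{Euler} when $\om_0$ has one sign, by a compactness argument that does not describe their shape. Equation \eqref{BR} is locally solvable for analytic sheets without end points \cite{SSBF}. Because of the Kelvin--Helmholtz instability it is ill-posed in Sobolev spaces \cite{CO}, and its sufficiently regular solutions are automatically analytic \cite{Lebeau,Wu}. This theory does not reach sheets that wind infinitely often around a point in the manner of an algebraic spiral.

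Such sheets are, however, the ones expected in aerodynamics. The wake of a wing is modelled by a flat sheet of finite width whose strength blows up at the two tips. In 1931 Kaden \cite{Kaden} proposed that each tip winds at once into a spiral $r\sim(t/\th)^\mu$, and that the early stage of this process is the self-similar evolution of a semi-infinite sheet. Betz \cite{Betz} related the circulation in the resulting vortex to the initial loading. Birkhoff and Fisher \cite{BF} later questioned whether sheets roll up at all. Kaden's picture has since been supported by asymptotic analysis \cite{Moore} and by computations, both for self-similar sheets with power-law circulation \cite{Pullin,PP} and for finite wakes \cite{Krasny}.

The rigorous theory of algebraic spirals has been developed for exactly self-similar flows. For vorticity given by a function, spirals were constructed in \cite{Elling,SWZ1,Choi1}; self-similar weak solutions with large data were obtained in \cite{Choi2,HQSZ}. The work closest to ours is that of Shao, Wei and Zhang \cite{SWZ2}, who constructed the first algebraic spiral vortex sheets. For each $\mu>1/2$ they found a self-similar solution of \eqref{BR} starting from $m$ equally spaced rays, with $m$ large. These sheets are unbounded and have infinite circulation and energy. Moreover, the self-similar ansatz removes the time variable, and with it the ill-posedness. It remained open whether a sheet of finite size rolls up, and whether self-similar spirals describe any data that are not exactly homogeneous. We answer both questions affirmatively.

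\subsection{Main results}
Let $S_0$ be a finite union of regular compact arcs, real-analytic up to and including their end points. The arcs are simple and disjoint, except that end points may coincide. We call the end points \emph{vertices}, and the pieces of arc issuing from a vertex $P$ its \emph{arms}. Let $\e^{\ii\phi_j}$ be the direction of the $j$-th arm at $P$, and let $\ell$ be arc length measured from $P$.

Let $\om_0=\varpi\dd\ell$, with $\varpi$ real-analytic on the open arcs. We call $\om_0$ a \emph{finite sheet of order $p>0$} if, on each arm, $\varpi$ is a finite sum
\[
\varpi=\sum_{k\ge0}\ell^{p_k-1}f_k(\ell),\qquad p=p_0<p_1<\cdots,\qquad f_k\text{ analytic at }0 .
\]
Write $a_j=f_0(0)$ for the $j$-th arm and $a_P=\sum_ja_j$. We call $\om_0$ \emph{$M$-nondegenerate} if, at every vertex, $a_P\ne0$, $\sum_j|a_j|\le M|a_P|$, and distinct arms meet at angles at least $1/M$.

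\begin{theorem}\label{main1}
For every $M\ge1$ there is $p_*>0$ with the following property. Let $0<p\le p_*$, let $\mu=1/(2-p)$, and let $\om_0$ be an $M$-nondegenerate finite sheet of order $p$. Then there are $T>0$ and a continuous map $Z:[0,T)\times S_0\to\C$, injective for each $t$, which solves \eqref{BR}. On the open arcs and for $t>0$, the map $Z$ is $C^1$ and $Z(t,\cdot)$ is a $C^{1,7/8}_{\rm loc}$ immersion. At each vertex $P$, with $c(t)=Z(t,P)$ and $\varsigma=\operatorname{sgn}a_P$, the following hold.
\begin{itemize}
\item \emph{Roll-up.} For every $t\in(0,T)$ the innermost part of the $j$-th arm is a curve
\[
\th\mapsto c(t)+r_j(t,\th)\e^{\ii(\phi_j+\varsigma\th)},\qquad 10^6\le\th<\infty .
\]
The ratio of $r_j(t,\th)$ to $\big(|a_P|t/(2\pi p\th)\big)^\mu$ lies in $[1/2,2]$. As $\th\to\infty$ it tends to a constant $\beta$ that is independent of $t$ and $j$.
\item \emph{Circulation in the core.} For every $t\in(0,T)$,
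\begin{equation}\label{Betz}
\lim_{r\to0}\frac{\om(t)\big(B(c(t),r)\big)}{\om_0\big(B(P,r)\big)}=\beta^{2-p}.
\end{equation}
\item \emph{Asymptotic self-similarity.} Let $Z_j(t,\ell)$ be the position of the point that starts on the $j$-th arm at arc length $\ell$. The limit
\[
z_j(\ell)=\lim_{t\to0}t^{-\mu}\big(Z_j(t,t^\mu\ell)-P\big)
\]
exists locally uniformly in $\ell>0$. The curves $t^\mu z_j(t^{-\mu}\ell)$ solve the Birkhoff--Rott equation starting from the rays $\e^{\ii\phi_j}\R_+$ with strengths $a_j\ell^{p-1}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, the velocity \eqref{BS} belongs to $C([0,T);L^2_{\rm loc}(\R^2))$ and is a weak solution of \eqref{Euler} in the whole plane. If $\om_0(\R^2)=0$, then $u\in C([0,T);L^2(\R^2))$ and $\|u(t)\|_{L^2}$ is constant.
\end{theorem}

We add two examples and a comment on scope.
\begin{enumerate}[1.]
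\item The wake of a wing with loading $(1-x^2)^p$ is the segment $[-1,1]$ with $\varpi=-\frac{\mathrm d}{\mathrm dx}(1-x^2)^p$. Here $M=1$ and the energy is finite. So for all $p$ below an absolute constant the wake rolls up into two counter-rotating one-armed spirals. The same holds for the loading $(1-x^2)^{1/2}+\delta(1-x^2)^p$ with any $\delta\ne0$.
\item The unit circle with the positive strength $|\sin(\ell/2)|^{p-1}$ has one vertex with two arms. For small $p$ it evolves as a Jordan curve of infinite length containing a double-branched spiral.
\item The constant $p_*$ is small and we do not compute it. Thus $\mu$ is close to $1/2$, whereas \cite{SWZ2} allows every $\mu>1/2$ under a symmetry of high order. We do not treat the purely elliptic loading $p=1/2$, or the continuation of a sheet past a curvature singularity. Uniqueness is proved only within the class of Theorem \ref{Thm.fix}.
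\end{enumerate}

\subsection{Difficulties and key ideas}
The usual remedy for the Kelvin--Helmholtz instability is to continue the Lagrangian label into a complex strip. This breaks down in a spiral. The winding angle $\th$ is unbounded, so a fixed imaginary shift of the label makes $\e^{\ii\th}$ exponentially large. We keep $\th$ real and let $\sigma=\log t$ vary in a complex sector opening towards $-\infty$. The material derivative is then close to $\pa_\sigma+\th\pa_\th$. On functions holomorphic in the sector, the inverse of this operator gains a full derivative $\th\pa_\th$ (Lemma \ref{Lem.max}). This is an instance of the maximal regularity theory of Da Prato and Grisvard \cite{DG}. The ill-posed term has order one and size $p$, so it becomes a small bounded perturbation.

Without symmetry the centre of the spiral moves. Also, the turns are expected to be elliptically distorted \cite{Moore}, by more than the distance between them. We therefore cannot use the monotonicity of the radius, on which the series expansion in \cite{SWZ2} rests. We estimate the Cauchy integral assuming only that successive turns are ordered (Lemma \ref{Lem.spiral}). The ordering is propagated by writing conservation of area in divergence form, a time-dependent analogue of an identity behind Elling's coordinates \cite{Elling}. From \cite{SWZ2} we take the parametrization by the polar angle, the type of weighted H\"older norm, the splitting of densities by mollification, and the cutoff argument at the centre.

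Finally, relative to the coordinate $\th$, particles drift towards both ends of an arc. The drift must vanish somewhere in between, and there analyticity in time gains nothing. In the middle of each arc we therefore use complex labels in a shrinking lens-shaped domain, with distance weights as in \cite{Walter}. The two real $\th$-axes are attached to the corners of the lens, and a single contraction is run on the whole set.

\subsection{Notations and conventions}
We fix $\al=7/8$. The function $\chi$ is smooth and nondecreasing, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$, and $\chi_k(\th)=\chi(10^{-k}\th)$. A prime denotes $\pa_\th$, except on variables such as $x'$. We write $O_B(\eta)$ for a function of norm $\lesssim\eta$ in a space $B$.

The parameters are chosen in the following order. First come a small slope $b$ and then a small $\eps$, both depending only on $M$, and we set $p_*=\eps^3$. Then come a large $L$, a small $b_0\in(0,b]$ and a small $T$, which depend on the data. Until Section \ref{Sec.final}, implicit constants depend only on $M$ and $b$. A constant $C_L$ may also depend on the data, $L$ and $b_0$, but not on $T$.

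\section{A road map of the proof}\label{Sec.road}

\subsection{Normal form of the data}
Put $\la=\la_P=(|a_P|/(2\pi p))^\mu$ and $\nu_j=a_j/|a_P|$. On an arc of length $\Lambda$ define a label $x\in\R$ by
\[
\ell=\Lambda\big/\big(1+\exp(-x-k_0-k_1\tanh k_2x)\big).
\]
The local label is $y=x$ at the first end and $y=-x$ at the second. Choose $k_0,k_1$ so that the distance to each end is asymptotic to $\la\e^y$, and choose $k_2>0$ with $|k_1|k_2<1$. Let $Z^0(x)$ be the position and write $\dd\om_0=g(x)\dd x$. Both functions are holomorphic near $\R$ and in two half-planes $|\Re x|>L_0$. As $\Re y\to-\infty$, uniformly in $\Im y$,
\begin{equation}\label{data}
Z^0=P+\la\e^{y+\ii\phi_j}(1+o(1)),\qquad g=2\pi p\la^2\e^{py}(\nu_j+o(1)).
\end{equation}
We take $L$ so large that these $o(1)$ terms and $|\e^y|$ are at most $\eps^3$ for $\Re y\le1-L/2$.

\subsection{Complex times and labels}
Let $t=\e^\sigma$, where $\sigma$ lies in the sector
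\[
\Sigma=\{|\Im\sigma|<\tfrac b2(\log T-\Re\sigma)\}.
\]
Put $\th_\pm=t\e^{\pm x/\mu}$. On each half $\pm\Re x\ge0$ we use the local label $y$ of the nearer end and write $\th=\th_\pm=t\e^{-y/\mu}$. To leading order, $\th$ is the angle through which the enclosed circulation turns the particle $y$. Let $\cD$ be the $\sigma$-derivative at fixed $x$. In the variables $(\sigma,\th)$,
\[
\cD=\pa_\sigma+\th\pa_\th .
\]

Set $y_\sigma=\mu(\sigma-\log10^5)$. The \emph{lens} $K_\sigma$ is the set of $x\in\C$ whose local label satisfies
\begin{equation}\label{lens}
|\Im(y-y_\sigma)|<b\Re(y-y_\sigma),\qquad |\Im y|<b_0+b(|\Re y|-L)_+-|t|^{1/15}.
\end{equation}
On it $|\th|\le10^5$. The \emph{axis} of an arm is the half-line $y=\mu(\sigma-\log\th)$ with real $\th\ge100$. It leaves the lens through the corner $y_\sigma$, at $\th=10^5$. Let
\[
d(\sigma,x)=\min\{1,\operatorname{dist}(x,\pa K_\sigma)\},\qquad d_\Sigma(\sigma)=\min\{1,\operatorname{dist}(\sigma,\pa\Sigma)\}.
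\]

\begin{lemma}\label{Lem.geom}
On the axes, $d\gtrsim1$ for $\th\le5\cdot10^4$. For $\tau\ge0$ we have $K_\sigma\subset K_{\sigma-\tau}$ and
\[
d_\Sigma(\sigma-\tau)\gtrsim\min\{1,d_\Sigma(\sigma)+\tau\},\qquad d(\sigma-\tau,x)\gtrsim d(\sigma,x)+\min\{\tau,1\}|\th(\sigma,x)|^{1/3}.
\]
\end{lemma}
\begin{proof}
The bound for $d_\Sigma$ is clear. Let $l=-\Re y_\sigma$. Then $|\Im y_\sigma|\le bl/2$, and $l$ is large when $T$ is small. Consider a point of the cone in \eqref{lens} with $\Re(y-y_\sigma)\le l/5$. It has $|\Im y|\le7bl/10$, while $b(|\Re y|-L)\ge b(4l/5-L)$. So it lies at distance more than $1$ from the boundary given by the second condition in \eqref{lens}. This proves the first claim. It also shows that this second boundary affects $d$ only where $|\th|\lesssim|t|^{1/5}$. Passing from $\sigma$ to $\sigma-\tau$ translates the cone by $-\mu\tau$ and moves the second boundary outwards by $|t|^{1/15}(1-\e^{-\tau/15})$. The remaining claims follow.
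\end{proof}

\subsection{Reformulation of the Birkhoff--Rott equation}
The unknowns are a pair $\xi=(\xi_1,\xi_2)$ of complex functions on the lens and axes of each arc, and a pair $(\wt c,\wt c^*)(\sigma)$ for each vertex. The centre is $c=P+\eps\la t^\mu\wt c$. From now on, the starred version of a formula is obtained by replacing $\ii,P,\wt c$ by $-\ii,P^*,\wt c^*$, and $Z^0$ by the holomorphic extension of its conjugate. The quantities $\sigma,x,\xi$ are left unchanged. With $h_\pm=1/(1+\e^{\mp x})$, and $\varsigma_\pm$ the signs at the two ends, put
\begin{equation}\label{Zout}
Z^{\rm out}=Z^0+\pa_xZ^0\Big[h_-\big(\e^{\ii\varsigma_-\th_-+\xi_1+\ii\xi_2}-1\big)-h_+\big(\e^{\ii\varsigma_+\th_+-\xi_1-\ii\xi_2}-1\big)\Big].
\end{equation}

Formulas for a single arm are written for a first end with $\varsigma=1$. For a second end, replace $\xi$ by $-\xi$. For $\varsigma=-1$, reflect the plane; this exchanges starred and unstarred quantities and changes the signs of $\om$ and $\xi_2$. Number the $J$ arms at $P$ cyclically so that $\phi_{j+1}=\phi_j-\delta_j$, with $\delta_j\ge1/M$ and $\sum\delta_j=2\pi$. For functions $f_j$ on their axes put
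\[
\Delta f_j(\th)=f_{j+1}(\th+\delta_j)-f_j(\th).
\]
This compares two successive turns at the same polar angle.

On the axes define
\begin{gather}
q=2\xi_1+\frac{\xi_2}\th,\qquad s=\frac{\xi_2}{2\th},\qquad Y=y+\chi_5s,\label{qs}\\
\g_0=\la^2\e^{py},\qquad \g=\frac1{2\pi}\sum_j\int_{-\infty}^{Y_j}g_j,\qquad \kappa=\frac\g{\g_0},\qquad r_j=\la\e^y(\kappa+q_j)^{1/2}.\label{kappa}
\end{gather}
Here $Y$ is the Lagrangian label of the point with parameter $\th$, and $2\pi\g$ is the circulation carried by larger values of $\th$. On the lens we set $Z=Z^{\rm out}$ and $Y=y$. On the axes we set
\begin{equation}\label{Z}
Z_j=(1-\chi_5)Z^{\rm out}+\chi_5\big(c+r_j\e^{\ii(\phi_j+\th)}\big).
\end{equation}
With $\dd\om=g(Y)\dd Y$, summed over all arcs, let
\[
W(z)=\frac1{2\pi}\int\frac{\dd\om}{z-Z},\qquad U^*=-\ii\pv W(Z),\qquad V^*=-\ii W(c).
\]
The contours are specified in Section \ref{Sec.Cauchy}. The starred formulas define $U$ and $V$. We shall solve
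\begin{equation}\label{system}
\cD Z-\frac{\cD Y}{\pa_yY}\,\pa_yZ=tU,\qquad \pa_\sigma c=tV,
\end{equation}
together with the starred equations. The first equation is \eqref{BR} written in the parameter $y$. The second determines the motion of the centre.

Replace $\pa_\sigma c$ by $tV$ in the first equation. We show in Section \ref{Sec.N} that it can then be solved algebraically for $\cD\xi$. Thus \eqref{system} takes the form
\begin{equation}\label{LN}
\cL[\xi,\wt c]=\cN[\xi,\wt c],\qquad \cL[\xi,\wt c]:=\big(\cD\xi_1,\ \cD\xi_2+2\Theta\xi_1,\ (\pa_\sigma+\mu)(\wt c,\wt c^*)\big),
\end{equation}
where $\cN$ contains no $\sigma$-derivative. Here $\Theta=\varsigma_-\th_-+\varsigma_+\th_+$ on the lens. On an axis the term from the opposite end is multiplied by $1-\chi_5$.

\subsection{Existence for the reformulated equation}
For $f$ on $[100,\infty)$ let $[f]_\th$ be its $C^\al$ seminorm on $[\th,\th+1]$. Define
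\[
\|f\|_{\cG^l}=\sup_\th\th^l\big(|f(\th)|+[f]_\th\big),\qquad \cG=\cG^{3/4},\qquad \|f\|_{\cG_*}=\sup_\th\big(|f(\th)|+\th^{3/4}[f]_\th\big).
\]
The same symbols are used on smaller half-lines. For a Banach space $B$, let $\cH(B)$ be the space of holomorphic $f:\Sigma\to B$ with finite norm
\[
\sup_\Sigma\big(\|f\|_B+d_\Sigma^{1/2}\|\pa_\sigma f\|_B\big).
\]

The Banach space $X$ consists of all $(\xi,\wt c,\wt c^*)$, with $\xi$ holomorphic in $(\sigma,x)$ on the lenses, for which
\begin{gather}
\sup_{\sigma\in\Sigma,\ x\in K_\sigma}|\th|^{-1/3}\big(|\xi|+|\cD\xi|+|\pa_x\xi|+d^{1-\al}|\pa_x^2\xi|\big),\label{X1}\\
\|(q,q')\|_{\cH(\cG)}+\|(\th\Delta q,s,\th s')\|_{\cH(\cG_*)}+\|(\wt c,\wt c^*)\|_{\cH(\C^2)}\label{X2}
\end{gather}
are finite. The norm is their maximum over all arcs and vertices. The term $\th\Delta q$ controls the gaps between turns.

A right-hand side $N=(N_1,N_2,N_c)$ has \emph{size $\eta$} if the following hold.
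\begin{enumerate}[(a)]
\item On the lenses, $N_1,N_2$ are holomorphic and $|N_k|+d^{1-\al}|\pa_xN_k|\le\eta|\th|^{2/3}$.
\item On the axes at each vertex,
\begin{equation}\label{struct}
\chi_4\,(2N_1+N_2/\th)_j=\th H_j'+f+R_j,
\end{equation}
where $f$ does not depend on $j$, and $H,f,R$ vanish for $\th\le10^4$. The functions $\chi_4N_2/\th$, $H$, $H'$, $\th\Delta H$, $f$, $R$, $\th\Delta R$ have norm at most $\eta$ in $\cH(\cG)$.
\item $\|N_c\|_{\cH(\C^2)}\le\eta$.
\end{enumerate}

\begin{theorem}\label{Thm.fix}
Equation \eqref{LN} has exactly one solution with $X$-norm at most $\eps/2$. For real $\sigma$ and $x$, the function $\xi$ is real and $\wt c^*$ is the conjugate of $\wt c$.
\end{theorem}

\subsection{Proof of Theorem \ref{Thm.fix}}
We use two propositions, proved in Sections \ref{Sec.L} and \ref{Sec.N}.

\begin{proposition}[Invertibility of $\cL$]\label{Prop.L}
If $N$ has size $\eta$, then $\cL[\xi,\wt c]=N$ has a unique solution in $X$, and its norm is $\lesssim\eta$.
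\end{proposition}

\begin{proposition}[Smallness of $\cN$]\label{Prop.N}
On the ball of radius $\eps$ in $X$, the map $\cN$ is well defined, its pointwise values depend holomorphically on the argument, and it has size $\lesssim\eps^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm.fix}]
The map $\cL^{-1}\cN$ is bounded by $C\eps^2$ on the ball of radius $\eps$. It is holomorphic by Lemma \ref{Lem.comp} below, since $\cL^{-1}$ is given by integration in $\sigma$. By Cauchy's estimate its derivative has norm at most $2C\eps$ on the closed ball of radius $\eps/2$. For $C\eps\le1/4$ it is a contraction of that ball. The equation is invariant under conjugating $\sigma$, $x$ and all unknowns while exchanging $\wt c$ and $\wt c^*$. The last assertion therefore follows from uniqueness.
\end{proof}

\section{Properties of the weighted H\"older spaces}\label{Sec.spaces}

The product rule for H\"older seminorms shows that $\cG_*$ is an algebra, that $\cG_*\cG^l\subset\cG^l$, and that $\th^{-1}\cG_*\subset\cG\subset\cG_*$.

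\begin{lemma}\label{Lem.comp}
Let $\Phi$ map a ball of radius $2r$ about $0$ in a complex Banach space $B_1$ into one of the above function spaces $B$. Assume that $\|\Phi\|_B\le\eta$ and that the pointwise values of $\Phi$ are holomorphic. Then $\Phi$ is holomorphic, and $\|\Phi\circ f\|_{\cH(B)}\lesssim\eta$ whenever $\|f\|_{\cH(B_1)}\le r$. The same holds for several arguments with different radii, and if $\Phi$ also depends holomorphically on $\sigma$ for $\Re\sigma<\log T+1$.
\end{lemma}
\begin{proof}
Cauchy's formula, applied pointwise, bounds the Taylor coefficients of $\Phi$ in the norm of $B$. So $\Phi$ is holomorphic, with derivative at most $\eta/r$ on the ball of radius $r$. Now apply the chain rule.
\end{proof}

For $F$ vanishing when $\th\le200$, the solution of $(\cD+k)v=F$ that vanishes there is
\[
\cR_kF(\sigma,\th)=\int_0^\infty\e^{-k\tau}F(\sigma-\tau,\e^{-\tau}\th)\dd\tau .
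\]

\begin{lemma}[Maximal regularity]\label{Lem.max}
On such functions, $\cR_1$ and $\th\pa_\th\cR_1$ are bounded on $\cH(\cG^l)$ for $l=3/4$ and $l=-1/4$. The operators $\cR_0$ and $\th\pa_\th\cR_0$ are bounded from $\cH(\cG)$ to $\cH(\cG_*)$.
\end{lemma}
\begin{proof}
Let $S_\tau f(\th)=f(\e^{-\tau}\th)$. Then $\|S_\tau f\|_{\cG^l}\le\e^{l\tau}\|f\|_{\cG^l}$, and $\e^{(l-1)\tau}$ is integrable. If $\|f\|_\cG\le1$, then
\[
|S_\tau f(\th)|\le(\e^{-\tau}\th)^{-3/4}\mathbf 1_{\{\e^{-\tau}\th\ge200\}},\qquad \th^{3/4}[S_\tau f]_\th\le\e^{-(\al-3/4)\tau}.
\]
Both bounds have $\tau$-integrals $\lesssim1$. Consequently, in each case of the lemma and for any family $f_\tau$,
\begin{equation}\label{family}
\Big\|\int_0^\infty\e^{-k\tau}S_\tau f_\tau\dd\tau\Big\|\lesssim\int_0^1\|f_\tau\|\dd\tau+\sup_{\tau\ge1}\|f_\tau\|,
\end{equation}
with the target norm on the left and the source norm on the right.

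Let $F$ have norm $1$ and $v=\cR_kF$. By Cauchy's estimate, $\|\pa_\sigma^2F\|\lesssim d_\Sigma^{-3/2}$. Since $\pa_\sigma$ commutes with $\cR_k$, Lemma \ref{Lem.geom} and \eqref{family} give $\|v\|\lesssim1$ and
\[
\|\pa_\sigma v\|\lesssim1+\int_0^1(d_\Sigma+\tau)^{-1/2}\dd\tau\lesssim1,\qquad
\|\pa_\sigma^2v\|\lesssim1+\int_0^1(d_\Sigma+\tau)^{-3/2}\dd\tau\lesssim d_\Sigma^{-1/2}.
\]
So $v$ and $\pa_\sigma v$ lie in the target space. Hence so does $\th v'=F-kv-\pa_\sigma v$.
\end{proof}

\section{Invertibility of $\cL$}\label{Sec.L}

This section proves Proposition \ref{Prop.L}. We may take $\eta=1$. The only bounded solution of the third equation is $\int_0^\infty\e^{-\mu\tau}N_c(\sigma-\tau)\dd\tau$, which is $O(1)$ in $\cH(\C^2)$. By \eqref{X1}, $\xi$ must tend to zero as $\Re\sigma\to-\infty$ at fixed $x$. So $\xi_1$, and then $\xi_2$, are determined by integration in $\sigma$. It remains to estimate them.

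\subsection{The lens}
Suppose that $|F|+d^{1-\al}|\pa_xF|\le|\th|^{2/3}$, so that $|\pa_x^2F|\lesssim|\th|^{2/3}d^{\al-2}$. Let $v=\int_0^\infty F(\sigma-\tau,x)\dd\tau$ and $h=|\th|^{1/3}\lesssim1$. Then $|v|+|\cD v|\lesssim h^2$, and Lemma \ref{Lem.geom} gives
\begin{align*}
|\pa_xv|&\lesssim h^2\int_0^\infty\e^{-2\tau/3}\big(h\min\{\tau,1\}\big)^{\al-1}\dd\tau\lesssim h,\\
|\pa_x^2v|&\lesssim h^2\int_0^\infty\e^{-2\tau/3}\big(d+h\min\{\tau,1\}\big)^{\al-2}\dd\tau\lesssim h\,d^{\al-1}.
\end{align*}
Taking $F=N_1$ and then $F=N_2-2\Theta\xi_1$, we find that \eqref{X1} is $\lesssim1$.

On the axes we have $d\gtrsim1$ for $\th\le5\cdot10^4$, and $\pa_\sigma|_\th=\cD+\mu\pa_y$. Cauchy's estimates in $x$ for $\xi$ and $\cD\xi$ therefore bound $\xi$ in $\cH(C^2[100,5\cdot10^4])$.

\subsection{The axes}
We have $\cD(\chi_4\xi_1)=\chi_4N_1+\th\chi_4'\xi_1$. Cut off the right side at a large value of $\th$, which does not affect the solution at smaller values. Lemma \ref{Lem.max} then bounds $\xi_1$ in $\cH(C^\al[100,10^6])$. By \eqref{qs},
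\[
(\cD+1)q=2N_1+\frac{N_2-2(\Theta-\th)\xi_1}\th,\qquad \cD s+\frac q2=\frac{N_2-2(\Theta-\th)\xi_1}{2\th}.
\]
Multiply by $\chi_4$. The commutators with $\chi_4$ and the terms containing $\Theta-\th$ are supported in $[10^4,10^6]$, and they are already bounded in $\cH(C^\al)$. Writing $q,s$ for $\chi_4q,\chi_4s$ and changing $R$, we obtain
\[
(\cD+1)q_j=F_j:=\th H_j'+f+R_j,\qquad \cD s=-q/2+O_{\cH(\cG)}(1),
\]
with $H,f,R$ as in (b).

Since $\th\pa_\th$ commutes with $\cR_k$, we have $q=\th\pa_\th\cR_1H+\cR_1(f+R)$. This is bounded in $\cH(\cG)$ by Lemma \ref{Lem.max}. Next, $F$ is bounded in $\cH(\cG^{-1/4})$, hence so is $\th q'$. Thus $q'$ is bounded in $\cH(\cG)$. The same lemma bounds $s$ and $\th s'$ in $\cH(\cG_*)$.

For the gaps we use the identity $\Delta(\th v')_j=\th(\Delta v_j)'+\delta_jv_{j+1}'(\th+\delta_j)$, with $v=q$ and $v=H$. Because $f$ is independent of $j$, we also have $\Delta f_j=\pa_\th\int_\th^{\th+\delta_j}f$. Therefore
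\[
\cD(\th\Delta q_j)=\th(\cD+1)\Delta q_j=\th A_j'+\th\Delta R_j-\th\Delta H_j,
\]
where
\[
A_j=\th\Delta H_j+\delta_j(H-q)_{j+1}(\th+\delta_j)+\int_\th^{\th+\delta_j}f=O_{\cH(\cG)}(1).
\]
So $\th\Delta q=\th\pa_\th\cR_0A+\cR_0(\th\Delta R-\th\Delta H)$ is bounded in $\cH(\cG_*)$. This proves Proposition \ref{Prop.L}. \qed

\section{The Cauchy integral}\label{Sec.Cauchy}

\subsection{Tightly wound spirals}
We use the Plemelj--Privalov theorem \cite{Musk} in the following form. Let $\zeta:\R\to\C$ satisfy $|\zeta'-\ii|\le1/10$ and $\|\zeta'\|_{C^\al}\lesssim1$. Let $G\in C^\al$ be supported in an interval of length $2$. Then $\int G\dd\zeta/(z-\zeta)$ is $C^\al$ on the closure of each side of the curve, with norm $\lesssim\|G\|_{C^\al}$. Its boundary values differ from the principal value by $\pm\pi\ii G$.

\begin{lemma}\label{Lem.spiral}
For $\th\ge100$ let $z_j=\e^{\zeta_j}$ with $\zeta_j=\rho_j(\th)+\ii(\phi_j+\th)$. Assume that the complex functions $\wt\rho_j=\rho_j+\mu\log\th$ satisfy
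\[
\|\wt\rho\|_{L^\infty}+\|\wt\rho'\|_\cG+\|\th\Delta\wt\rho\|_{\cG_*}\lesssim\eps .
\]
Let $k_j$ vanish for $\th\le200$, with $\th^{1+p\mu}k_j=O_{\cG_*}(p)$. Then the curves $z_{j,\tau}=z_j\e^{\tau\Delta\rho_j}$, $0\le\tau<1$, are simple and pairwise disjoint. The improper integrals $\int k_j/z_j\dd\th$ converge and are $O(p)$. Finally, the function
\[
I(z)=\sum_j\int\Big(\frac z{z-z_j}+\frac z{z_j}\Big)k_j\dd\th
\]
satisfies, on $\th\ge10^3$ and uniformly in $\tau\in[0,1]$,
\begin{equation}\label{Iest}
I(z_{j,\tau}(\th))=\sum_n\int_\th^\infty k_n+\th^{-p\mu}O_\cG(p).
\end{equation}
For $\tau=0,1$ the limit from $0<\tau<1$ is meant.
\end{lemma}
\begin{proof}
\emph{Step 1: ordering.} Extend the index to $n\in\Z$, with $\rho_{n+J}=\rho_n$ and $\phi_{n+J}=\phi_n-2\pi$. For $\nu=n+\tau$ put
\[
\varrho_\nu(\vartheta)=(1-\tau)\rho_n(\vartheta-\phi_n)+\tau\rho_{n+1}(\vartheta-\phi_{n+1}).
\]
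The curves $\vartheta\mapsto\varrho_\nu(\vartheta)+\ii\vartheta$, $\nu\in\R$, are all the lifts of the $z_{j,\tau}$ to the logarithmic plane. We have $|\varrho_\nu'|\le1/10$, so each lift is simple. Also $\Delta\rho_j=-\mu\log(1+\delta_j/\th)+O(\eps/\th)$. Hence, for $\nu_1<\nu_2$, the number $\varrho_{\nu_1}(\vartheta)-\varrho_{\nu_2}(\vartheta)$ is nonzero with argument in $[-\pi/4,\pi/4]$. If the two lifts met, at parameters $\vartheta$ and $\vartheta_2$, this number would equal $(\vartheta_2-\vartheta)(\ii+e)$ with $|e|\le1/10$. That is impossible.

\emph{Step 2: decaying densities.} For densities $G_j$ vanishing when $\th\le150$, put
\[
\mathcal C[G](\zeta)=\sum_j\int\mathcal K(\zeta_j-\zeta)G_j\dd\zeta_j,\qquad \mathcal K(w)=\frac1{\e^w(1-\e^w)}.
\]
Then $I(\e^\zeta)=\mathcal C[k/\zeta'](\zeta)$. The kernel has simple poles on $2\pi\ii\Z$. Away from them, it and its derivative are $O(\min\{|\e^{-w}|,|\e^{-2w}|\})$.

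Let $l=7/4+p\mu$ and $\|G\|_{\cG^l}\le1$. Split $G$ by a smooth partition of unity into pieces supported in $[n-1,n+1]$. We estimate $\mathcal C[G]$ on the image of a rectangle $[\th,\th+1]\times[0,1]$ under $\zeta_j+\tau\Delta\rho_j$. By Step 1 this set lies on one closed side of every lifted arm. So the Plemelj--Privalov theorem applies to every piece that passes nearby, however small the distance. Such pieces have $n\sim\th$. For all other pieces we use the bound on $\mathcal K$. Thus the $C^\al$ norm of $\mathcal C[G]$ on this set is
\begin{equation}\label{sum}
\lesssim\sum_nn^{-l}\min\{(n/\th)^\mu,(n/\th)^{2\mu}\}\lesssim\th^{1-l},
\end{equation}
because $l-1=2\mu-1/4$ lies strictly between $\mu$ and $2\mu$.

\emph{Step 3: the oscillation of $I$.} Now take $G=k/\zeta'$. Then $|G|\lesssim p\th^{-1-p\mu}$ and $[G]_\th\lesssim p\th^{-l}$. Let $G_1$ be a mollification of $G$ at scale $1$. Both $G-G_1$ and $G_1'$ are $O_{\cG^l}(p)$. Integration by parts gives
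\[
\int\frac k z\dd\th=\int\big((G-G_1)\zeta'+G_1'\big)\e^{-\zeta}\dd\th
\]
on each arm. The boundary term vanishes, and the integrand on the right is $O(p\th^{-3/4-\mu})$. This proves the second assertion. In the same way $\pa_\zeta\mathcal C[G_1]=\mathcal C[G_1'/\zeta']$. Apply \eqref{sum} to $G-G_1$ and to $G_1'/\zeta'$. It follows that $I(z_{j,\tau})$ has $C^\al$ seminorm $\lesssim p\th^{1-l}$ on each rectangle $[\th,\th+1]\times[0,1]$. The jumps of $I$ across the arms are $2\pi|G|\lesssim p\th^{1-l}$ in modulus.

\emph{Step 4: the mean of $I$.} Follow $z_{j,1/2}$ from $\th$ to $\th+2\pi$, and close the loop by varying $\nu$ at fixed $\vartheta$. The loop has bounded length in $\zeta$ and winds once around $0$. It crosses each arm once, transversally, at a parameter in $[\th,\th+2\pi]$. Its winding number is therefore $1$ around the later part of each arm. It is $0$ around the earlier part, which leads to points of larger modulus. Hence
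\[
\frac1{2\pi\ii}\oint I\,\frac{\dd z}z=\sum_n\int_\th^\infty k_n+O(p\th^{-1-p\mu}).
\]
By Step 3, the values of $I$ on the loop differ from $I(z_{j,\tau}(\th))$ by $O(p\th^{1-l})$. This gives \eqref{Iest}.
\end{proof}

In the rest of this section and in the next, $(\xi,\wt c,\wt c^*)$ has norm less than $\eps$. Every statement has a starred counterpart with the same proof.

\subsection{The velocity on the lens}
The lens has the form $\{f_-(\Re x)<\Im x<f_+(\Re x)\}$, where $f_\pm$ are $b$-Lipschitz and $f_-(x)=-f_+(-x)$. By \eqref{X1} and the Hardy--Littlewood lemma, $\pa_x\xi$ is $C^\al$ up to the boundary. Its local norm is $\lesssim\eps$ where $\Re y\le-L-1$, and at most $C_L$ elsewhere.

A \emph{contour} is the graph of a $b$-Lipschitz function $f$ that joins the two corners in $\overline{K_\sigma}$ and satisfies $|f(x)+f(-x)|<3b_0$, continued by the two axes. We use the same contour on all arcs. The admissible $f$ form a convex set. Every point of $K_\sigma$ lies on a contour. Indeed, take a convex combination of $f_\pm$ on the half containing the point, and on the other half take $2f(0)-f(-x)$, truncated to $[f_-,f_+]$.

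Let $x\in K_\sigma$ and $x'$ be points of a contour, possibly on different arcs. Suppose both lie on arms at $P$, with $\Re y,\Re y'\le-L/2$. Then
\begin{equation}\label{sep}
|Z(x)-Z(x')|\gtrsim\la\big(|\e^y|+|\e^{y'}|\big)\times\begin{cases}\min\{1,|y-y'|\}&\text{on the same arm},\\1&\text{on different arms}.\end{cases}
\end{equation}
To see this, note that $\big|\th-|\th|\big|\le10^5b$ on the lens and $|c-P|\le\eps^2\la|t|^\mu$. If $|\Re(y-y')|\ge1$, the two values of $|Z-P|$ differ by a factor of at least $2$. Otherwise both values of $|\th|$ are at most $10^6$. There, after a common rotation and scaling, the arms are $C^1$-close to the disjoint embedded curves $\e^{y+\ii(\phi_j+\th)}$ with real $y$ and $\th$. This is where $b$ is fixed in terms of $M$. For all other pairs $x,x'$, the bound \eqref{sep} holds with $C_L^{-1}$ in place of $\la(|\e^y|+|\e^{y'}|)$. This follows from the embeddedness of $S_0$, once $b_0$ and $T$ are small.

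Given $x\in K_\sigma$, take a contour through $x$. On the arc of $x$, let it bypass $x$ along either side of the circle of radius $b\,d(\sigma,x)$. We define $\pv W(Z(x))$ as the mean of the two resulting integrals. By \eqref{sep}, convexity and Cauchy's theorem, this does not depend on the contour. It is holomorphic in $(\sigma,x)$ and in the unknowns. In the real case it is the usual principal value.

Write $F=O_K(\eta)$ if $|F|+d^{1-\al}|\pa_xF|\lesssim\eta$.

\begin{lemma}\label{Lem.lens}
On the lens, $\ii(Z-P)U^*=\g_0(1+O_K(\eps^2))$ where $\Re y\le-L-2$, and $U^*=O_K(C_L)$ elsewhere.
\end{lemma}
\begin{proof}
Let $\Re y\le-L-2$. We split $(Z-P)W(Z)$ into four parts.

First consider $|\Re(y'-y)|\le1$. On the arm of $x$ write $\dd\om=G\dd Z$. Then $G$ has $C^\al$ norm $\lesssim p|\g_0|/|Z-P|$. The integral of the constant $G(x)$ is an explicit logarithm times $G(x)$. By \eqref{sep}, the integral of $G(x')-G(x)$ is controlled by $\int|x'-x|^{\al-1}|\mathrm dx'|\lesssim1$. For the $x$-derivative, differentiate under the integral and make the same subtraction. This leads to
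\[
\int_{|x'-x|\ge bd}|x'-x|^{\al-2}|\mathrm dx'|\lesssim d^{\al-1}.
\]
On the other arms the kernel is bounded. So this part is $\g_0O_K(p)$.

In the remaining parts the kernel is holomorphic in $Z(x)$ on a disc of radius $\sim|Z-P|$, so it suffices to bound values. On $\Re y+1\le\Re y'\le-L/2$ the kernel $(Z(x)-P)/(Z(x)-Z(x'))$ is $O(|\e^{y-y'}|)$. By \eqref{data} this part is $O(p|\g_0|)$.

On $\Re y'\le\Re y-1$ the kernel is $1+O(|\e^{y'-y}|+\eps^2)$. The measure there has mass $2\pi\g_0(1+O(\eps^3))$, total variation $\lesssim|\g_0|$, and density $\lesssim p|\g_0|$. So this part is $\g_0(1+O(\eps^2))$.

The rest of the sheet is at distance at least $C^{-1}\e^{-L/2}$ from $P$ and has total variation at most $C$. Here $C$ depends only on the data. Its contribution is at most $C\e^{L/2-(1-p)L}|\g_0|\le\eps^3|\g_0|$ for large $L$.

When $\Re y>-L-2$, the argument for the first part applies with constants $C_L$, and the kernel is bounded by $C_L$ elsewhere.
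\end{proof}

\subsection{The velocity on the axes}
For points on the axes, and for $V$, we use the contour
\[
f(x)=\operatorname{sgn}(\Im y_\sigma)\min\{|\Im y_\sigma|,\,b(|x|-L)_+\}\quad(x\le0),\qquad f\text{ odd}.
\]
It contains the whole of both axes and otherwise runs inside the lens. Where an axis meets the lens, the two definitions of $U^*$ agree.

Fix a vertex $P$. Write $W=W_{\rm near}+W_{\rm far}$, where $W_{\rm near}$ is generated by $\chi_2\dd\om$ on the axes at $P$. Put
\[
\wt W(\sigma,z)=\la^{-1}t^{1-\mu}W_{\rm far}(P+\la t^\mu z),\qquad|z|<1/30 .
\]
We claim that
\begin{equation}\label{far}
\|\wt W\|_{\cH(H^\infty)}\lesssim\eps^3,
\end{equation}
where $H^\infty$ denotes the bounded holomorphic functions on this disc. On the support of the far measure, $|Z-P|\ge\la|t|^\mu/20$. By \eqref{data}, the arms at $P$ with $\Re y\le-L/2$ contribute $O(p)$ to $\wt W$. The rest contributes at most $C_L|t|^{1-\mu}\le\eps^3$. To differentiate in $\sigma$, keep $\th$ fixed on all axes and keep $x$ fixed on the remainder of the contour. The derivatives of the integrands are controlled by \eqref{X2} and by the bound on $\cD\xi$ in \eqref{X1}. The moving points $\th=100$ give boundary terms of the two sizes just found. So the same bounds hold with an extra factor $d_\Sigma^{-1/2}$, which proves \eqref{far}.

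Each quantity estimated below on the axes at $P$ is a holomorphic function of $\sigma$ and of the values at $\sigma$ of $q,s,\wt c,\wt c^*,\wt W,\wt W^*$. Our estimates use only the norms of these values and the inequality $\Re\sigma<\log T+1$. They remain valid if the norms are doubled. By Lemma \ref{Lem.comp}, \emph{each bound in a space $B$ therefore also holds in $\cH(B)$}. So we may fix $\sigma$.

From \eqref{kappa},
\[
\th\kappa'=p\mu\kappa+(2\pi\g_0)^{-1}\sum_jg_j(Y_j)\big(\th(\chi_5s_j)'-\mu\big).
\]
With \eqref{data} and $\sum\nu_j=1$ this gives
\begin{equation}\label{kest}
\kappa-1,\quad\th\kappa',\quad\th\g'/\g_0=O_{\cG_*}(\eps^3).
\end{equation}
Write $Z_j=c+\la t^\mu z_j$. For $\th\ge3\cdot10^5$ we have $\wt\rho_j=\frac12\log(\kappa+q_j)$. For $\th\le10^6$ we have $\wt\rho_j=O(\eps)$ in $C^{1,\al}$. So the $z_j$ satisfy the hypotheses of Lemma \ref{Lem.spiral}. For $\th\ge10^4$ define
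\[
\cI_{j,\tau}(\th)=\frac{(z-c)(W(z)-W(c))}{\g_0(\th)}\quad\text{at }z=c+\la t^\mu z_{j,\tau}(\th),\qquad
\cI_j=\frac{\ii(Z_j-c)(U^*-V^*)}{\g_0}.
\]

\begin{lemma}\label{Lem.axis}
We have $|V^*|\lesssim\eps^3\la|t|^{\mu-1}$. Both $\cI_{j,\tau}$ and $\cI_j$ equal $\kappa+O_\cG(\eps^3)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{Lem.spiral} with
\[
k_j=\la^{-2}t^{-p\mu}\chi_2\,g_j(Y_j)\big(\mu/\th-(\chi_5s_j)'\big).
\]
Then $\sum_j\int_\th^\infty k_j=2\pi\kappa\th^{-p\mu}$ for $\th\ge300$, which gives the claims for $W_{\rm near}$. By \eqref{far}, $W_{\rm far}$ contributes $O(\eps^3\la|t|^{\mu-1})$ to $V^*$. Its contribution to $\cI_{j,\tau}$ is $O(\eps^3\th^{p\mu}|z_{j,\tau}|^2)=O(\eps^3/\th)$, together with its $\th$-derivative. Finally, the principal value is the mean of the two boundary values.
\end{proof}

\section{Smallness of $\cN$}\label{Sec.N}

This section proves Proposition \ref{Prop.N}. The equation for the centre is $(\pa_\sigma+\mu)\wt c=t^{1-\mu}V/(\eps\la)$. Its right side is $O(\eps^2)$ by Lemma \ref{Lem.axis}, which gives (c).

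\subsection{The lens}
Here $Y=y$, and $Z$ depends on $\xi$ only through $\xi_1+\ii\xi_2$. For $\Re y\le-L-2$, \eqref{data} and \eqref{Zout} give
\[
\frac{\cD Z}{Z-P}=\ii\th(1+O_K(\eps^3))+(1+O_K(\eps^3))\,\cD(\xi_1+\ii\xi_2).
\]
By Lemma \ref{Lem.lens}, $tU/(Z-P)=\ii\th\e^{-2\xi_1}(1+O_K(\eps^2))$. Together with the starred equation, \eqref{system} becomes
\[
\cD(\xi_1\pm\ii\xi_2)=\mp2\ii\th\xi_1+O_K(\eps^2|\th|).
\]
Since $\Theta=\th(1+O_K(\eps^3))$, we get $N_1,N_2=O_K(\eps^2|\th|^{2/3})$.

On the rest of the lens, $|\th|\le C_LT$. The coefficient of $\cD(\xi_1+\ii\xi_2)$ in $\cD Z$ is then close to $\pa_xZ^0\ne0$, and $N_1,N_2=O_K(C_L|\th|)$. This is $O_K(\eps^2|\th|^{2/3})$ for small $T$. So (a) holds.

\subsection{The transition zone}
Let $10^4\le\th\le10^7$. Divide the first equation of \eqref{system} and its starred version by $\la\e^{y\pm\ii(\phi_j+\th)}$. We obtain a linear system for the values of $\cD\xi$ on the arms at $P$. We compare it with the following model. In \eqref{Z}, put $\mu=1/2$, $\kappa=1$, $c=P$ and $Z^{\rm out}=P+\la\e^{y+\ii(\phi_j+\th)+\xi_1+\ii\xi_2}$. Then
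\[
Z-P=\la\e^{y+\ii(\phi_j+\th)+\rho+\ii\varphi},\qquad\rho=\xi_1+\chi_5s+O(|\xi|^2),\qquad\varphi=(1-\chi_5)\xi_2+O(|\xi|^2),
\]
and similarly for $Z^*$. Take $tU=\ii\th\e^{-2\rho}(Z-P)$. By \eqref{data}, \eqref{kest} and Lemma \ref{Lem.axis}, the coefficients and right sides of the true system and of the model differ by $O(\eps^2)$ in $C^\al$.

With $w=-\cD Y/(\th Y')$, the model reads
\begin{gather*}
\cD(\chi_5s)+w\big(\th(\chi_5s)'-\tfrac12\big)=0,\qquad\cD\rho+w\big(\th\rho'-\tfrac12\big)=0,\\
\cD\varphi+w\th(1+\varphi')=\th(\e^{-2\rho}-1).
\end{gather*}
It is solved by $\xi=0$. Linearizing there gives $w=2\cD(\chi_5s)$, and then
\[
\cD(\rho-\chi_5s)=0,\qquad\cD(\varphi+2\th\chi_5s)=-2\th(\rho-\chi_5s).
\]
These are the equations $\cD\xi_1=0$ and $\cD\xi_2+2\th\xi_1=0$. Hence the true system is uniquely solvable for $\cD\xi$, and
\begin{equation}\label{trans}
N_1,N_2=O(\eps^2)\quad\text{in }C^\al[10^4,10^7].
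\end{equation}

\subsection{The spiral}
Let $\th\ge10^6$ and $n_j=\kappa+q_j$. The operator on the left of \eqref{system} is $\pa_\sigma+(1+w)\th\pa_\th$. Also $t(U-V)/(Z-c)=\ii\th\cI^*/n$. So the system is equivalent to
\begin{gather}
\cD s=w(\mu-\th s'),\qquad1+w=\frac{\cI+\cI^*}{2n},\label{seq}\\
\pa_\sigma n+2\mu n+\frac{2\th\psi}{\g_0}=0,\qquad\psi:=\frac{\g_0}2\Big[\cI\Big(\frac{r'}r+\ii\Big)+\cI^*\Big(\frac{r'}r-\ii\Big)\Big].\label{neq}
\end{gather}
By Lemma \ref{Lem.axis}, $w=-q+O_\cG(\eps^2)$. Since $\mu-1/2=O(p)$, it follows that
\begin{equation}\label{N2}
\frac{N_2}{2\th}=w(\mu-\th s')+\frac q2=O_\cG(\eps^2).
\end{equation}

It remains to find the structure \eqref{struct}. In the real case, $\psi$ is the derivative along the sheet of the stream function in the frame of the centre. The flux through the gap between two successive turns is
\[
\Phi_j=\frac{\g_0}2\,\Delta\log r_j\int_0^1\big(\cI_{j,\tau}+\cI_{j,\tau}^*\big)\dd\tau .
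\]
We claim that
\begin{equation}\label{flux}
\Phi_j'=\Delta\psi_j .
\end{equation}
Apply Cauchy's theorem to $(W(z)-W(c))\dd z$ on the image of a rectangle in $(\th,\tau)$. Do the same for the starred form, and average. This gives \eqref{flux} with boundary values in place of principal values. A gap lying to the left of the curve $Z$ lies to the right of $Z^*$, and both curves carry the same measure. So the two Plemelj terms cancel, and \eqref{flux} follows.

Write $\log r_j=\bar\rho+v_j$, where $\bar\rho=\log(\la\e^y\kappa^{1/2})$ and $v_j=\frac12\log(1+q_j/\kappa)$.

\begin{lemma}\label{Lem.flux}
There are functions $e_j$ with $e,e',\th\Delta e=O_\cG(\eps^3)$ such that
\[
\psi_j=\g\bar\rho'+(\g v_j+\g_0e_j)'.
\]
\end{lemma}
\begin{proof}
Put
\[
\wt\psi_j=\psi_j-\g\bar\rho'-(\g v_j)',\qquad\wt\Phi_j=\Phi_j-\int_\th^{\th+\delta_j}\g\bar\rho'-\Delta(\g v)_j .
\]
By \eqref{flux}, $\wt\Phi_j'=\Delta\wt\psi_j$. By Lemma \ref{Lem.axis} and \eqref{kest},
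\[
\wt\psi=(\psi-\g r'/r)-\g'v=\g_0O_\cG(\eps^3).
\]
Next,
\[
\wt\Phi_j=\big(\Phi_j-\g\Delta\log r_j\big)-\int_\th^{\th+\delta_j}(\g-\g(\th))\bar\rho'-\big(\g(\th+\delta_j)-\g(\th)\big)v_{j+1}(\th+\delta_j).
\]
Since $\th\Delta\log r=O_{\cG_*}(1)$, each of the three terms is $\g_0\th^{-1}O_\cG(\eps^3)$. Define
\[
(\g_0e_j)(\th)=-\sum_{k\ge0}\wt\Phi_{j+k}(\th+\delta_j+\dots+\delta_{j+k-1}).
\]
The series converges and gives $e=O_\cG(\eps^3)$. The derivatives of its partial sums telescope and tend to $\wt\psi_j$. Thus $(\g_0e)'=\wt\psi$ and $\Delta(\g_0e)=\wt\Phi$. As $\th\g_0'=-p\mu\g_0$, the bounds on $e'$ and $\th\Delta e$ follow.
\end{proof}

Set
\[
H_j=q_j-\kappa\log(1+q_j/\kappa)-2e_j .
\]
The function $q-\kappa\log(1+q/\kappa)$ vanishes to second order at $q=0$. So \eqref{X2}, \eqref{kest} and Lemma \ref{Lem.flux} give $H,H',\th\Delta H=O_\cG(\eps^2)$. Moreover $2(\g v+\g_0e)=\g_0(q-H)$, and hence
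\[
\frac{2\th\psi}{\g_0}=\th\kappa'-2\mu\kappa+\th(q-H)'-p\mu(q-H).
\]
Insert this into \eqref{neq} and use $2\mu-p\mu=1$. The result is
\[
(\cD+1)q_j=\th H_j'-p\mu H_j-\cD\kappa .
\]
By \eqref{kappa} and \eqref{seq},
\[
\cD\kappa=(2\pi\g_0)^{-1}\sum_kg_k(Y_k)\,w_k(\mu-\th s_k')=O_\cG(\eps^3),
\]
and this does not depend on $j$. With this value of $\cD\kappa$, the right side of the equation for $q$ is $2N_1+N_2/\th$.

Now \eqref{struct} holds with $\chi_6H$ in place of $H$ and with $f=-\chi_6\cD\kappa$. The remainder $R$ is $-p\mu\chi_6H$ plus terms supported in $[10^4,10^7]$. These terms are $O(\eps^2)$ in $C^\al$, by \eqref{trans} and the bound on $H$. Together with \eqref{N2}, this proves (b) and Proposition \ref{Prop.N}. \qed

\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}\label{Sec.final}

\subsection{Shape of the sheet}
Take the solution of Theorem \ref{Thm.fix} at real times. Since $\pa_yY=1+O(\eps)$, each arc can be reparametrized by its Lagrangian label. Then \eqref{system} becomes \eqref{BR}, with the stated regularity. We have $r_j\to0$ as $\th\to\infty$, so $Z$ extends continuously to the vertices with $Z(t,P)=c(t)$. It is injective by \eqref{sep} and Lemma \ref{Lem.spiral}. On the lens $|Z-Z^0|\lesssim|\pa_xZ^0||\th|^{1/3}$, and on the axes $|Z-P|\lesssim\la t^\mu$. So $Z(t,\cdot)$ tends uniformly to the identity as $t\to0$. Finally,
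\begin{equation}\label{radius}
r_j=\la(t/\th)^\mu(\kappa+q_j)^{1/2},
\end{equation}
which gives the two-sided bound on the radius.

We turn to the limit $t\to0$. The \emph{tangent problem} at $P$ is obtained by keeping only the arms at $P$, extending them to full rays, and dropping the $o(1)$ terms in \eqref{data}. In it,
\[
Z^{\rm out}=P+\la\e^{y+\ii(\phi_j+\th)+\xi_1+\ii\xi_2},\qquad\Theta=\th,
\]
and the lens is the whole cone $\{|\arg\th|<b\log(10^5/|\th|)\}$. Contours are $b$-Lipschitz graphs in this cone, and the integrals converge at infinity since $p<1$. The proofs of Propositions \ref{Prop.L} and \ref{Prop.N} apply, with all terms involving $L$, $b_0$ and $T$ absent. By scaling, $\cL^{-1}\cN$ preserves the class of unknowns that depend on $\th$ only. So the tangent problem has exactly one such solution $(\xi^\infty,\wt c^\infty)$ of norm at most $\eps/2$. It is a self-similar solution of the Birkhoff--Rott equation starting from the tangent rays.

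Let $\sigma_n\to-\infty$ be real, and consider $\xi(\sigma+\sigma_n,\th)$ and $\wt c(\sigma+\sigma_n)$. Their domains exhaust $\sigma\in\C$, with $\th$ in the cone or on the axis. By the theorems of Montel and Arzel\`a--Ascoli, a subsequence converges locally in $C^1$. The limit obeys the same bounds. For fixed $\th$ it is entire and bounded in $\sigma$, hence independent of $\sigma$.

The rescaled velocities converge as well. Near the singularity this follows from the uniform H\"older bounds. The outer tails are uniformly small by the proof of Lemma \ref{Lem.lens}. The inner tails have total variation $O(\th^{-p\mu})$, and those of $V$ are controlled by Step 3 of Lemma \ref{Lem.spiral}. So the limit solves the tangent problem and equals $(\xi^\infty,\wt c^\infty)$. Since the limit does not depend on the subsequence, the asymptotic self-similarity follows.

By \eqref{seq}, $|\cD s|\lesssim\th^{-3/4}$. Hence, for $\th\ge\th_1\ge10^6$,
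\[
s_j(\sigma,\th)=s_j\big(\sigma-\log(\th/\th_1),\th_1\big)+O(\th_1^{-3/4}).
\]
The same estimate for $s_j^\infty$ shows that $s_j^\infty(\infty)$ exists. Letting first $\th\to\infty$ and then $\th_1\to\infty$, we get $s_j(\sigma,\th)\to s_j^\infty(\infty)$ for every $\sigma$. By \eqref{data} and \eqref{kappa},
\[
\kappa\to\beta^2:=\sum_j\nu_j\e^{ps_j^\infty(\infty)},\qquad q_j\to0\qquad(\th\to\infty).
\]
With \eqref{radius} this gives the limit of the radius. It also gives $2\pi\g\sim2\pi\la^{2-p}\beta^{2-p}r_j^p$. Since $\om_0(B(P,r))\sim2\pi\la^{2-p}r^p$, we obtain \eqref{Betz}. Theorem \ref{main1} is proved. \qed

\subsection{Behavior of the velocity field}
From here on, constants may depend on the data. Let $r=|z-c(t)|\le10^{-4}\la t^\mu$, with $z$ off the sheet. Then $z=c+\la t^\mu z_{j,\tau}(\th)$ for some $j,\tau$ and some $\th\sim tr^{-1/\mu}$. Define $\th_r$ by $\bar\rho(\th_r)=\log r$. Then $\th/\th_r=1+O(\th^{-3/4})$, and Lemma \ref{Lem.axis} gives
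\begin{equation}\label{vel}
u-\dot c=v^0+v^1,\qquad v^0=\g(\th_r)\frac{\ii(z-c)}{r^2}=O(r^{p-1}),\qquad v^1=O(r^{p-1}\th^{-3/4}).
\end{equation}
The field $v^0$ is a circular flow. For $t$ in a compact subset of $(0,T)$ we have $v^1=O(r^{1/2})$.

For any other $z$, let $r$ be the distance to the nearest centre. Within a small multiple of $r$ from $z$, the sheet consists of a bounded number of arcs. After rescaling by $r$ these are uniformly $C^{1,\al}$, with strength $O(r^{p-1})$ in $C^\al$. The Plemelj--Privalov theorem bounds their contribution, and the rest is estimated as in Lemma \ref{Lem.lens}. Since also $|\dot c|\lesssim t^{\mu-1}$, we get
\begin{equation}\label{ubound}
|u(t,z)|\lesssim\sum_P|z-c_P(t)|^{p-1},\qquad0\le t<T.
\end{equation}
So $u(t)$ is bounded in $L^k_{\rm loc}$ for some $k>2$. As $t\to t_0$ it converges pointwise off the sheet at time $t_0$, which is a null set. Hence $u\in C([0,T);L^2_{\rm loc})$. If $\om_0(\R^2)=0$, then $u=O(|z|^{-2})$ at infinity, and $u\in C([0,T);L^2)$.

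\subsection{Weak solutions and conservation of energy}
In view of the continuity in time, it suffices to show that
\[
\mathcal E(\eta):=\iint u\cdot\pa_t\nabla^\perp\eta+(u\otimes u):\nabla\nabla^\perp\eta=0\qquad\text{for all }\eta\in C_c^\infty((0,T)\times\R^2).
\]
Suppose first that $\nabla\eta=0$ near the centres. On the support of $\nabla\eta$ the sheet is a finite union of $C^{1,\al}$ arcs, and $u$ is continuous up to each side. Integration by parts on each side, as in \cite{LNS}, gives
\[
\mathcal E(\eta)=-\iint(\pa_t\eta+U\cdot\nabla\eta)\dd\om\dd t .
\]
This vanishes by \eqref{BR}.

For general $\eta$, let $\varphi_\delta=1-\chi(|z-c(t)|/\delta)$ and $\eta_\delta=\varphi_\delta\,(\eta-\eta(t,c(t)))$. Subtracting one such function for each centre reduces $\eta$ to the previous case. So we need $\mathcal E(\eta_\delta)\to0$ as $\delta\to0$. With $v=u-\dot c$, which is divergence-free,
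\[
\mathcal E(\eta_\delta)=\iint u\cdot\nabla^\perp(\pa_t+\dot c\cdot\nabla)\eta_\delta+(v\otimes v):\nabla\nabla^\perp\eta_\delta .
\]
The first integrand is $O(|u|)$ and is supported in $r\le3\delta$. In the second, $v^0\otimes v^0$ contributes nothing, because a circular flow in $L^2$ is a steady weak solution. By \eqref{vel}, $v\otimes v-v^0\otimes v^0=O(r^{-1/2})$, while $|\nabla^2\eta_\delta|\lesssim\delta^{-1}$. Thus $\mathcal E(\eta_\delta)=O(\delta^{1/2})$, and $u$ is a weak solution.

Finally let $\om_0(\R^2)=0$. By \eqref{ubound}, $u\otimes u$ is bounded in $L^k(\R^2)$ for some $k>1$, and the pressure $\Pi$ is its double Riesz transform. Away from the centres, $u$ and $\Pi$ are continuous up to each side of the sheet, and the sheet moves with the normal velocity of the fluid. The jump relation for momentum then shows that $\Pi$ is continuous across the sheet. So the local energy identity holds away from the centres. It remains to show that the flux
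\[
\int\big(\tfrac12|u|^2v+\Pi u\big)\cdot\nabla\varphi_\delta
\]
tends to zero, locally uniformly in $t\in(0,T)$.

Let $\Pi^0(r)$ be the pressure of $v^0$. Near the centre,
\[
-\operatorname{div}\nabla(\Pi-\Pi^0)=\operatorname{div}\operatorname{div}(v\otimes v-v^0\otimes v^0).
\]
The tensor on the right is in $L^3$, so $\Pi-\Pi^0\in L^3$ there. The term $(\frac12|v^0|^2+\Pi^0)\,v\cdot\nabla\varphi_\delta$ integrates to zero because $v$ has no flux through circles. The term $\Pi^0\dot c\cdot\nabla\varphi_\delta$ integrates to zero by symmetry. Since $v\cdot\nabla\varphi_\delta=v^1\cdot\nabla\varphi_\delta$, what remains is bounded by $|\nabla\varphi_\delta|$ times a function in $L^3$. Its integral is $O(\delta^{1/3})$. So the energy is conserved, and Theorem \ref{main2} is proved. \qed

\end{document}
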